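# Optimal inference on network moments under degeneracy of any order

Claude

*Autonomous unpublished manuscript*

**Abstract.** The U-statistic that estimates a moment of an exchangeable network has standard deviation of order $n^{-k/2}$, where $k$ measures its degeneracy. We ask whether this is the best possible precision. For polynomial-time procedures it cannot be improved by a power of $n$: under the planted clique hypothesis, this holds for every moment and at every model with non-degenerate edge noise. Without the computational restriction it can be. We construct confidence intervals, valid over all graphons, that are shorter than the standard deviation by an arbitrarily large power of $n$. We also determine the optimal rate for every network moment at every block model, when validity is required over models of bounded rank. Its exponent is the value of an integer program of vertex-cover type, and the exponent for polynomial-time procedures is the value of a fractional relaxation. Both are attained without knowledge of the model or its degeneracy. For moments built from forests the two coincide, and no rank condition is needed.

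## 1. Introduction

### 1.1. Motivation

Dependence between the edges $e_{ij}$ of a weighted directed network is commonly summarized by moments. Du, Zhang and Zhou (2024) study four of them: the reciprocity, same-sender, same-receiver and sender-receiver effects. Their tests detect effects of size $n^{-1/2}$ when the estimator is non-degenerate, and of size nearly $n^{-1}$ when it is degenerate. They prove corresponding lower bounds at particular models, and they interpret the degeneracy status as a measure of difficulty for any method.

Degeneracy can be of any order, and high orders occur at the most basic null model. Suppose the edges are i.i.d. with mean $\mu$.

- **Example 1.** The estimator of the same-sender effect $\mathrm{Cov}(e_{12},e_{13})$ has standard deviation of order $n^{-3/2}$.
- **Example 2.** For the path effect $\mathbb E(e_{12}-\mu)(e_{23}-\mu)(e_{34}-\mu)$, which underlies degree assortativity, the order is $n^{-2}$.
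- **Example 3.** For the clique effect $\mathbb E\prod_{i<j\le v}(e_{ij}-\mu)$ with $v\ge4$, the order is $n^{-v/2}$.

None of these is the optimal rate. Up to logarithms, the shortest nonparametrically valid confidence interval has length $n^{-1}$ in Example 1 and $n^{-7/4}$ in Example 2. In Example 3 the optimal length over models of bounded rank is $n^{-(v-3/2)}$, while polynomial-time procedures are held to $n^{-v/2}$. This paper gives the general rule behind these exponents.

### 1.2. Literature review

The method of moments for exchangeable networks was developed by Bickel, Chen and Levina (2011), with higher-order theory in the non-degenerate case by Zhang and Xia (2022). Janson and Nowicki (1991) introduced the graph-indexed Hoeffding decomposition that describes the degenerate cases. Bhattacharya, Chatterjee and Janson (2023), Chatterjee, Dan and Bhattacharya (2024) and Shao et al. (2022) treat degenerate subgraph counts. For two-way arrays, uniform inference across degeneracy regimes is studied by Menzel (2021) and Hounyo et al. (2026), and for general kernels by Le Minh (2026). This literature concerns the distribution of the usual statistic. It does not determine whether another statistic could be more precise.

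Optimality results exist for particular problems. Besides those of Du, Zhang and Zhou (2024), they include signed polygon tests in block models (Jin, Ke and Luo, 2021) and model-based inference on reciprocity (Feng et al., 2026). Bangachev and Bresler (2025) compare signed subgraph counts as tests of a block model against the Erdős–Rényi graph. We know of no earlier determination of the optimal rate for a general network moment.

Several of our tools are borrowed. Evaluating an honest interval at a single model follows Low (1997) and Cai, Low and Xia (2013). Shortening an interval after a goodness-of-fit test follows Hoffmann and Nickl (2011), and our scan resembles that of Butucea and Ingster (2013). Our planted clique reduction is in the line of Berthet and Rigollet (2013). It uses the Gaussianization idea of Ma and Wu (2015) and the random rotations of Brennan and Bresler (2019). Section 4 relies on the parity tensors of Frieze and Kannan (2008) and Brubaker and Vempala (2009).

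### 1.3. Our contributions

First, we prove lower bounds for every moment at every model with non-degenerate edge noise. They are expressed through two combinatorial exponents, $\beta$ for all procedures and $\beta^*$ for polynomial-time procedures. The same reduction shows that the U-statistic is rate-optimal among polynomial-time procedures over its own degeneracy class.

Second, we construct two intervals that attain $\beta$ and $\beta^*$ simultaneously at all block models. The main step is a counting lemma that converts checks on the residuals into sharp bounds on all their subgraph densities.

Third, we show that the gap between statistical and computational precision persists in the fully nonparametric model, where it can be arbitrarily large. So the interpretation of degeneracy as intrinsic difficulty fails in general, although it survives as a computational lower bound.

### 1.4. Reference chart for main results

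Upper bounds in the chart hold up to logarithms. Polynomial-time lower bounds hold up to $n^{o(1)}$ and assume the planted clique hypothesis.

| Moment | True model | Validity required over | Procedures | Optimal length | Theorems |
|---|---|---|---|---|---|
| any | any | its degeneracy class | polynomial time | $n^{-k/2}$ | 5.2(ii) |
| any | block model | bounded rank | all | $n^{-\beta}$ | 3.1, 5.1 |
| any | block model | bounded rank | polynomial time | $n^{-\beta^*}$ | 3.1, 5.2(i) |
| forest | block model | all models | either | $n^{-\beta}$ | 3.1, 5.1 |
| $H_\ell$, with $k=5\ell$ | Erdős–Rényi | all graphons | all | $n^{-(3\ell-1)}$ | 4.1, 5.1 |

All proofs are in the appendices.

## 2. Problem set up: moments of exchangeable networks

### 2.1. Models and moments

Fix a map $\phi:\mathbb R^2\to[-1,1]^m$, and call $D_{ij}=\phi(e_{ij},e_{ji})$ the features of the dyad $(i,j)$. We assume $D_{ji}=JD_{ij}$ for a symmetric permutation matrix $J$, and set $D_{ii}=0$. For weights in $[-1,1]$, the choice $\phi(a,b)=(a,b,ab)$ covers the four network effects.

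A *model* $P$ has i.i.d. latent variables $X_i$. Given these, the dyads $(e_{ij},e_{ji})$, $i<j$, are independent with laws $P_{X_i,X_j}$, where $P_{y,x}$ is the reversal of $P_{x,y}$. This is the Aldous–Hoover form of an exchangeable network. Let $f(x,y)$ and $\Sigma(x,y)$ be the mean and covariance of the features under $P_{x,y}$.

Let $\mathcal M$ be the class of all models. Let $\mathcal M_R$ be the class in which each coordinate $f^s$ has the form $f^s(x,y)=\sum_{l\le R}a_l(x)b_l(y)$ for all $x,y$. In a *block model* with $q$ blocks, $f(x,y)=f_{z(x)z(y)}$ for a label $z\in[q]$ with probabilities $\pi_a>0$. Merging blocks if necessary, we take the rows $(f_{ab})_b$ to be distinct.

A *kernel* $h$ is a nonconstant function of $(D_{uw})_{u<w\le r}$ that is affine in each $D_{uw}$ and invariant under relabelling the $r$ nodes. When the edges take finitely many values, indicator features put every symmetric function of $r$ nodes in this form. The *network moment* is $\theta(P)=\mathbb E_Ph$. The U-statistic $U_n$ averages $h$ over all $r$-subsets of the $n$ nodes. We call $h$ a *forest kernel* if the pairs occurring in each of its monomials form a forest.

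The lower bounds require some noise on the edges. The intervals do not.

**Assumption 1.** For some $\kappa>0$, $\Sigma(x,y)\succeq\kappa I$ for all $x,y$.

Intervals $I_n$ are *honest* over a class $\mathcal Q$ at level $1-\alpha$ if $\liminf_n\inf_{Q\in\mathcal Q}Q\{\theta(Q)\in I_n\}\ge1-\alpha$. We ask how short they can be at a fixed $P\in\mathcal Q$. The associated testing problem is
$$H_0:Q=P\qquad\text{versus}\qquad H_a:Q\in\mathcal Q,\ \ |\theta(Q)-\theta(P)|\ge\delta_n. \tag{2.1}$$
An honest interval gives a test, which accepts when $I_n$ contains $\theta(P)$ and $|I_n|<\delta_n$. Hence, if the two error probabilities of every test sum to at least $1-\alpha-o(1)$, then $\limsup_nP(|I_n|<\delta_n)\le3\alpha$. Lower bounds for (2.1) also apply to the composite null $\theta=\theta(P)$.

### 2.2. Support graphs and degeneracy

Let $F$ range over undirected graphs with $V(F)\subseteq[r]$, where isolated vertices are allowed. Write $v(F)$ for the number of vertices and $i(F)$ for the number of isolated ones. For a set $E$ of pairs, let $h_E(x)\in(\mathbb R^m)^{\otimes E}$ be the mixed derivative of $h$ in $(D_e)_{e\in E}$, evaluated at $D_{uw}=f(x_u,x_w)$. Let $\mathsf E_u$ integrate out $x_u$, and put
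$$g_F=\prod_{u\text{ isolated in }F}(I-\mathsf E_u)\prod_{u\notin V(F)}\mathsf E_u\ h_{E(F)}. \tag{2.2}$$
Expand $h$ in the dyads, and insert $I=\mathsf E_u+(I-\mathsf E_u)$ at each vertex not covered by $E$. This gives the exact identity
$$h\big((f(x_u,x_w)+d_{uw})_{u<w}\big)=\theta(P)+\sum_{F\ne\emptyset}\Big\langle g_F(x),\bigotimes_{e\in E(F)}d_e\Big\rangle . \tag{2.3}$$
The *support* $\mathcal S(P)$ consists of the nonempty $F$ for which $g_F$ is not almost surely zero. Following Janson and Nowicki (1991), the *principal degree* is $k=\min\{v(F):F\in\mathcal S(P)\}$. The non-degenerate case is $k=1$. The next statement is essentially theirs.

**Proposition 2.1.** Under Assumption 1, $\mathrm{Var}_P(U_n)\asymp n^{-k}$.

### 2.3. Two exponents

A *leaf* is a vertex of degree one, and an edge containing a leaf is *pendant*. Give an edge the weight $\omega_e=\frac12$, $\frac34$ or $1$ according as it contains zero, one or two leaves. For *levels* $\lambda_u\in[0,1]$ on the non-isolated vertices, define
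$$c_F(\lambda)=\frac{i(F)}2+\sum_u\lambda_u+\sum_{uw\in E(F)}\omega_{uw}(1-\lambda_u-\lambda_w)_+ .$$

**Definition 2.2.** Let $\beta(F)$ be the minimum of $c_F$ over levels in $\{0,1\}$. Let $\beta^*(F)$ be its minimum over levels in $[0,1]$ that lie in $\{0,1\}$ at both ends of every pendant edge. Set
$$\beta(P)=\min_{F\in\mathcal S(P)}\beta(F),\qquad\beta^*(P)=\min_{F\in\mathcal S(P)}\beta^*(F).$$

In the least favorable alternatives, vertex $u$ of $F$ is played by a fraction $n^{-\lambda_u}$ of the population. A group at level 1 may be missing from the sample. A group at level $\frac12$ has the size of a planted clique at the computational threshold.

**Lemma 2.3.**

(i) The minimum defining $\beta^*(F)$ is attained with levels in $\{0,\frac12,1\}$.

(ii) $\beta^*(F)\le\min\{\beta(F),v(F)/2\}$, and $\beta^*(F)=\beta(F)$ if $F$ is bipartite.

(iii) Adding an edge increases each of $\beta(F)-i(F)/2$ and $\beta^*(F)-i(F)/2$ by at most 1.

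| $F$ | $v(F)/2$ | $\beta^*(F)$ | $\beta(F)$ |
|---|---|---|---|
| single vertex | $1/2$ | $1/2$ | $1/2$ |
| star with $j\ge1$ edges | $(j+1)/2$ | $1$ | $1$ |
| path with three edges | $2$ | $7/4$ | $7/4$ |
| cycle $C_v$ | $v/2$ | $v/2$ | $v/2$ |
| $K_{a,b}$, $a\le b$ | $(a+b)/2$ | $a$ | $a$ |
| clique $K_v$, $v\ge4$ | $v/2$ | $v/2$ | $v-3/2$ |

## 3. Inference for a general network moment

### 3.1. Construction of the intervals

Fix $R$ and write $L=\log n$. In this section we suppose that $2n$ nodes are observed, which affects only constants. Split them into halves $N_1$ and $N_2$.

*Step 1: fit a block model on $N_1$.* Join $i$ and $j$ when
$$\max_{l\in N_1\setminus\{i,j\}}\Big|\sum_{s\in N_1}\langle D_{is}-D_{js},D_{ls}\rangle\Big|\le n^{3/4}.$$
This is the dissimilarity of Zhang, Levina and Zhu (2017). Take the connected components as blocks. The step fails if there are more than $R$ of them or if one is a singleton. Let $\hat\pi_a$ be the block proportions, and $\hat f_{ab}$ the average of $D_{ij}$ over distinct $i,j$ in blocks $a,b$. Let $\hat\theta$ and $\hat g_F$ be the quantities in (2.2)–(2.3) computed from $(\hat\pi,\hat f)$.

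*Step 2: label $N_2$.* For $i\in N_2$, average $D_{ij}$ over each block of $N_1$, and let $z_i$ index the nearest row of $\hat f$. For distinct $i,j\in N_2$ put $\rho_{ij}=D_{ij}-\hat f_{z_iz_j}$, and put $\rho_{ii}=0$.

*Step 3: check the residuals.* All indices below run over $N_2$, and $\|\cdot\|$ is the operator norm. Each inequality is required for all blocks $a,b$ and all coordinates $s\le m$.

- **(T1)** $\ |\#\{i:z_i=a\}-n\hat\pi_a|\le L\sqrt n$ and $\big|\sum_{z_i=a,\,z_j=b}\rho^s_{ij}\big|\le Ln$.
- **(T2)** $\ \max_i\big|\sum_{j:z_j=b}\rho^s_{ij}\big|\le L\sqrt n$ and $\big|\sum_i\sum_{j\ne l:\,z_j=z_l=b}\rho^s_{ij}\rho^s_{il}\big|\le Ln^{3/2}$.
- **(T3)** $\ \|\rho^s\|\le L\sqrt n$.
- **(T4)** $\ \|\rho^s_{A\times A}\|\le L\sqrt{|A|}$ for every $A\subseteq N_2$.

*Step 4: report the interval.* Set
$$I_n=\hat\theta\pm\sum_{F\neq\emptyset}\|\hat g_F\|_\infty\Big(\frac{L^3}n\Big)^{\beta(F)}\qquad\text{if (T1)–(T4) hold},$$
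$$I_n^*=\hat\theta\pm\sum_{F\neq\emptyset}\|\hat g_F\|_\infty\Big(\frac{L^3}n\Big)^{\beta^*(F)}\qquad\text{if (T1)–(T3) hold}.$$
If Step 1 or a required check fails, report the fallback interval $U_{2n}\pm\|h\|_\infty L/\sqrt n$.

Only (T4) takes exponential time, so $I_n^*$ is computable in polynomial time.

### 3.2. Theoretical guarantees

**Theorem 3.1.** Fix a kernel $h$ and an integer $R$.

(i) The coverage probabilities of $I_n$ and $I_n^*$ tend to 1 uniformly over $\mathcal M_R$.

(ii) If $h$ is a forest kernel, the coverage probability of $I_n^*$ tends to 1 uniformly over $\mathcal M$.

(iii) For every block model $P$ with at most $R$ blocks there is a constant $C$ such that, with probability tending to 1,
$$|I_n|\le C\Big(\frac{\log^3n}{n}\Big)^{\beta(P)},\qquad|I_n^*|\le C\Big(\frac{\log^3n}{n}\Big)^{\beta^*(P)}.$$

Inverting either interval gives a uniformly valid test of the composite hypothesis $\theta=\theta_0$.

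## 4. Improving on the U-statistic without a rank condition

Consider undirected binary networks with $D_{ij}=2e_{ij}-1$. For $\ell\ge3$, let $H_\ell$ consist of two disjoint $\ell$-cliques whose corresponding vertices are joined by disjoint paths of length four. It has $5\ell$ vertices. Let $\theta=\mathbb E\prod_{e\in E(H_\ell)}D_e$. At $P=G(n,\frac12)$ the support consists of the copies of $H_\ell$, so $U_n$ has standard deviation of order $n^{-5\ell/2}$.

**Theorem 4.1.** There is an interval for $\theta$ whose coverage tends to 1 uniformly over all graphons, and whose length at $G(n,\frac12)$ is at most $n^{-(3\ell-1)}(\log n)^{5\ell+1}$ with probability tending to 1. Moreover, $\beta(H_\ell)\le3\ell-1$, so by Theorem 5.1 the exponent is optimal.

Up to logarithms, this interval is shorter than the standard deviation of $U_n$ by the factor $n^{\ell/2-1}$.

## 5. Optimality

In Sections 5.1 and 5.2, $P$ is any fixed model satisfying Assumption 1. It need not have finite rank. Let $\mathcal Q(P)$ be $\mathcal M_{R_0+r^2}$ if $P\in\mathcal M_{R_0}$ with $R_0$ minimal, and $\mathcal M$ if there is no such $R_0$.

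### 5.1. Optimality among all procedures

**Theorem 5.1.** For every $\alpha\in(0,1)$ there are $c_0>0$ and models $Q_n\in\mathcal Q(P)$ such that
$$|\theta(Q_n)-\theta(P)|\ge c_0\,n^{-\beta(P)},$$
and the two error probabilities of any test of $P$ against $Q_n$ based on $n$ nodes sum to at least $1-\alpha$.

Suppose that some support graph on $k$ vertices is bipartite, or that $k\le3$. Then $\beta(P)\le k/2$, by Lemma 2.3 and because the triangle has $\beta=3/2$. In these cases no honest interval improves on the rate of the U-statistic.

### 5.2. Optimality among polynomial-time procedures

**Assumption 2** (planted clique hypothesis). Fix $\delta\in(0,\frac12)$. Select each vertex of $G(N,\frac12)$ independently with probability $N^{-1/2-\delta}$, and complete the selected set to a clique. For every randomized polynomial-time test between this graph and $G(N,\frac12)$, the two error probabilities sum to at least $1-o(1)$.

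We charge unit cost for real arithmetic and for sampling from the distributions used in the reduction. All draws that involve $P$ can be made before the input graph is seen.

Define the *degeneracy class*
$$\mathcal V_n=\{Q\in\mathcal M:\mathrm{Var}_Q(U_n)\le C_0n^{-k}\},$$
where $k$ is the principal degree at $P$ and $C_0$ is a large enough constant depending on $h$.

**Theorem 5.2.** Suppose Assumption 2 holds and fix $\delta>0$. In each of the following cases, the type-I error and the worst-case type-II error of any polynomial-time test of (2.1) sum to at least $1-o(1)$:

(i) $\mathcal Q=\mathcal Q(P)$ and $\delta_n=n^{-\beta^*(P)-\delta}$;

(ii) $\mathcal Q=\mathcal Q(P)\cap\mathcal V_n$ and $\delta_n=n^{-k/2-\delta}$.

By Chebyshev's inequality, $U_n\pm(C_0/\alpha)^{1/2}n^{-k/2}$ is honest over $\mathcal V_n$. Part (ii) therefore says that the U-statistic has the optimal polynomial-time exponent over that class. Theorem 4.1 shows that the restriction to polynomial time cannot be removed.

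### 5.3. Matching rates and limitations

**Corollary 5.3.** Let $P$ be a block model with $q$ blocks satisfying Assumption 1, and let $R\ge q+r^2$. The optimal length at $P$ of intervals honest over $\mathcal M_R$ is $n^{-\beta(P)}$, up to logarithms. Under Assumption 2, the optimal exponent for polynomial-time intervals is $\beta^*(P)$. For a forest kernel the two exponents agree, and they are unchanged when honesty is required over $\mathcal M$.

We have not determined the optimal rate over all of $\mathcal M$ for general kernels containing cycles, and it may differ from $n^{-\beta}$. We have shown that $\beta$ and $\beta^*$ are attained only at block models. The true model is fixed, so sparse networks are not covered, and the features are bounded. The intervals are designed to attain rates and are conservative by logarithmic factors.

## Appendix A. Preliminaries

Let $\mathcal F_V$ be generated by the latent variables and dyads within the node set $V$. Let $T$ be the average of a function $\varphi$ of $j$ nodes over all ordered $j$-tuples of distinct nodes. Two copies of $\varphi$ are conditionally independent given the variables and dyads on their common nodes. Counting overlapping pairs and applying Cauchy–Schwarz gives
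$$\mathrm{Var}(T)\le C_j\sum_{\emptyset\ne V\subseteq[j]}n^{-|V|}\,\mathrm{Var}\{\mathbb E(\varphi\mid\mathcal F_V)\}. \tag{A.1}$$
We use Chebyshev's inequality in the form
$$\mathbb P(|T|\le b)\ge\alpha\quad\Longrightarrow\quad|\mathbb ET|\le b+\{\mathrm{Var}(T)/\alpha\}^{1/2}. \tag{A.2}$$

**Proof of Proposition 2.1.** Put $d_{uw}=D_{uw}-f(X_u,X_w)$ in (2.3) and average over $r$-subsets. Then $U_n-\theta(P)$ is a sum over the copies in $[n]$ of the support graphs, and a copy with $v$ vertices has a coefficient of order $n^{-v}$. Distinct copies give orthogonal terms, because one of them has an edge or an isolated vertex that the other lacks. By Assumption 1, each term has positive variance. There are of order $n^v$ copies of each support graph with $v$ vertices. ∎

**Proof of Lemma 2.3.** (i) Fix the levels that must be integers. The function $c_F$ is affine on each cell cut out by the hyperplanes $\lambda_u\in\{0,\frac12,1\}$ and $\lambda_u+\lambda_w=1$, so it is minimized at a vertex of a cell. At such a point, every component of the graph of tight edges contains an odd cycle or a coordinate fixed in $\{0,\frac12,1\}$. Hence the point is half-integral. This is the standard argument for vertex covers (Nemhauser and Trotter, 1974).

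(ii) Clearly $\beta^*\le\beta$. On a component that is a single edge, use the levels 0 and 1. Elsewhere give level 0 to the leaves, 1 to their neighbors and $\frac12$ to the other vertices. The cost is at most $v(F)/2$.

If $F$ is bipartite, take a half-integral minimizer. Add $s$ to the levels equal to $\frac12$ on one side, and subtract $s$ from those on the other side. The cost is affine in $s\in[-\frac12,\frac12]$, so an endpoint gives an integral minimizer.

(iii) Give level 1 to an endpoint of the new edge with the larger degree. If the other endpoint is a leaf, give it level 0. The weights of the old edges do not increase, and the integrality constraints still hold. ∎

## Appendix B. Proof of Theorem 3.1

Put $\epsilon=L^2/n$. We use the following standard fact.

**(N)** Let $W$ be an $n\times n$ matrix with zero diagonal whose pairs $(W_{ij},W_{ji})$ are independent, centered and bounded by 2. With probability $1-o(1)$, uniformly in its law, $\|W_{A\times A}\|\le\frac12L\sqrt{|A|}$ for all $A$.

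Indeed, for unit vectors $a,b$, Hoeffding's inequality gives $\mathbb P(|a^\top Wb|>\frac14L\sqrt{|A|})\le2e^{-cL^2|A|}$. Take a union bound over $\frac14$-nets, which contain at most $9^{2|A|}$ pairs, and over the at most $n^{|A|}$ sets of each size.

### B.1. What the checks imply

Let the data come from $Q$. Condition on the latent variables and dyads in $N_1$, and suppose Step 1 succeeded. Then $(\hat\pi,\hat f)$ is fixed and the pairs $(X_i,z_i)$, $i\in N_2$, are i.i.d. Given these pairs, the dyads in $N_2$ are independent with their original laws. So $N_2$ follows a model with latent variable $x=(X,z)$, which has the same moment and mean function as $Q$. We call it $Q$ again, and integrate with respect to its latent law. Define
$$\Delta(x,y)=f_Q(x,y)-\hat f_{z(x)z(y)},\qquad d_b^s(x)=\int_{z(y)=b}\Delta^s(x,y)\,dy,\qquad d=\max_{s,b}|d_b^s|.$$
Below, $\lesssim$ hides constants depending only on $\alpha,R,m,r$.

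**Lemma B.1.** Suppose that (T1)–(T3) hold with conditional probability at least $\alpha$. For $n\ge n_0(\alpha,R,m)$:

- **(C1)** $\|\Delta^s\|_{L^2\to L^2}\lesssim\epsilon^{1/2}$. If $Q\in\mathcal M_R$, then also $\iint|\Delta|^2\lesssim\epsilon$.
- **(C2)** $|Q(z=a)-\hat\pi_a|\lesssim\epsilon^{1/2}$ and $\big|\iint_{z(x)=a,\,z(y)=b}\Delta^s\big|\lesssim\epsilon$.
- **(C3)** There is a set $Z$ with $Q(Z)\lesssim\epsilon$ such that $d_0=d\,1_{Z^c}$ satisfies $\|d_0\|_\infty\lesssim\epsilon^{1/2}$ and $\|d_0\|_2\lesssim\epsilon^{3/4}$.

If $Q\in\mathcal M_R$ and (T1)–(T4) hold with conditional probability at least $\alpha$, then also:

- **(C4)** $\iint_{A\times A}|\Delta|^2\lesssim\epsilon\,Q(A)$ for every measurable $A$.

*Proof.* (C1) For unit functions $\varphi,\psi\in L^2$, let $T$ be the average of $\rho^s_{ij}\varphi(x_i)\psi(x_j)$. It has mean $\langle\varphi,\Delta^s\psi\rangle$ and variance $O(1/n)$. By Markov's inequality, $\sum_i\varphi(x_i)^2$ and $\sum_i\psi(x_i)^2$ are at most $4n/\alpha$ outside an event of probability $\alpha/2$. So (T3) gives $|T|\lesssim\epsilon^{1/2}$ with probability at least $\alpha/2$, and (A.2) applies. If $Q\in\mathcal M_R$, then $\Delta^s$ has rank at most $2R$, which gives the second claim.

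(C2) Apply (A.2) to the two statistics in (T1), normalized as averages. By (A.1) and (C1), their variances are $\lesssim1/n$ and $\lesssim\epsilon/n+n^{-2}\lesssim\epsilon^2$.

(C3) Let $Z=\{d>3\epsilon^{1/2}\}$. By Hoeffding's inequality, with probability $1-o(1)$ every row sum in (T2) is within $L\sqrt n$ of $(n-1)d_b^s(x_i)$. Hence, with probability at least $\alpha/2$, the checks hold and no node lies in $Z$. This forces $\{1-Q(Z)\}^n\ge\alpha/2$, so $Q(Z)\lesssim1/n$. It also shows that the checks hold with probability at least $\alpha/2$ under the latent law $Q'=Q(\cdot\mid Z^c)$.

Fix $s,b$, and let $d'$ be $d_b^s$ computed under $Q'$. Then $\|d'-d_b^s\|_\infty\lesssim1/n$. Under $Q'$, the second statistic in (T2), normalized as an average, has mean $\gamma=\int d'^2\,dQ'$. Its kernel has a center $i$ and two ends $j,l$. The second moments of the conditional expectations in (A.1) are bounded as follows.

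- Given the center: $\int d'^4\,dQ'\lesssim\epsilon\gamma$.
- Given one end: $\lesssim\|\Delta^s\|^2\gamma\lesssim\epsilon\gamma$.
- Given the center and one end: $\lesssim\gamma$.
- Given both ends: $\lesssim\|(\Delta^s)^\top\Delta^s\|_{\rm HS}^2\lesssim\epsilon$.
- Given all three nodes: $\lesssim1$.

The variance is therefore $\lesssim\epsilon^2\gamma+\epsilon^3$. By (A.2), $\gamma\lesssim\epsilon^{3/2}+\epsilon\sqrt\gamma$, and so $\gamma\lesssim\epsilon^{3/2}$.

(C4) Put $p=Q(A)$ and $w=\iint_{A\times A}(\Delta^s)^2$. If $np\le1$, then $w\le4p^2\le4p/n$. Suppose $np>1$, and let $B$ be the set of nodes with $x_i\in A$. With probability at least $\alpha/2$, three things hold together: (T4), the bound $|B|\lesssim np$, and (N) for the noise $D^s_{ij}-f_Q^s(x_i,x_j)$.

On that event the matrix $(\Delta^s(x_i,x_j))_{i,j\in B}$ has rank at most $2R$ and norm at most $2L\sqrt{|B|}+2$. Its squared entries thus sum to $\lesssim L^2np$. The average of $\Delta^s(x_i,x_j)^21_A(x_i)1_A(x_j)$ has mean $w$, and by (A.1) its variance is $\lesssim pw/n+w/n^2\lesssim pw/n$. Now (A.2) gives $w\lesssim\epsilon p+(pw/n)^{1/2}$, so $w\lesssim\epsilon p$. ∎

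### B.2. A counting lemma

Let $F$ have no isolated vertices. Assign a block $a_u$ to each vertex and a coordinate $\Delta_e$ of $\Delta$ to each edge, and put
$$\mathcal I(F)=\int\prod_{e=uw}\Delta_e(x_u,x_w)\prod_u1\{z(x_u)=a_u\}\,dx.$$

**Lemma B.2.** Assume (C1)–(C3). If $Q\in\mathcal M_R$ or $F$ is a forest, then $|\mathcal I(F)|\lesssim\epsilon^{\beta^*(F)}$. If (C4) also holds, then $|\mathcal I(F)|\lesssim\epsilon^{\beta(F)}$.

*Proof.* The integral is multiplicative over components and the exponents are additive. A single edge is covered by (C2). So assume that $F$ is connected and has at least three vertices.

Integrate out the leaves. The coordinates of $\Delta$ are closed under transposition, so a vertex $u$ with $l_u$ leaves acquires a weight bounded by $d^{\,l_u}$. For each $u$ with $l_u\ge1$, split the integral according to whether $x_u\in Z$, and consider one of the resulting terms.

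Let $S_0$ consist of the vertices restricted to $Z$ and those with $l_u\ge2$. By (C3), their weights have $L^1$ norm $\lesssim\epsilon$. Fix their variables, which turns their edges into bounded weights on the other vertices. Let $F_0$ be $F$ without the leaves and $S_0$, and let $T$ be the set of its vertices with $l_u=1$. It remains to bound $\epsilon^{|S_0|}|\mathcal J|$, where
$$\mathcal J=\int\prod_{e\in E(F_0)}\Delta_e\prod_{u\in V(F_0)}w_u(x_u)\,dx,$$
with $|w_u|\lesssim d_0$ for $u\in T$ and $|w_u|\lesssim1$ otherwise.

*The exponent $\beta^*$.* Take $y_e,y_u\in[0,\frac12]$, with $y_u=0$ for $u\notin T$, such that $y_u+\sum_{e\ni u}y_e\le1$ at every vertex of $F_0$. We claim that
$$|\mathcal J|\lesssim\epsilon^{\sum_ey_e+\sum_{u\in T}(1+y_u)/2}. \tag{B.1}$$
For $u\in T$, interpolation in (C3) gives $\|w_u\|_{1/y_u}\lesssim\epsilon^{(1+y_u)/2}$.

Finner's (1992) inequality states that $\int\prod_j|\varphi_j|\le\prod_j\|\varphi_j\|_{1/y_j}$ on a product of probability spaces, provided that for each variable the $y_j$ of the functions depending on it sum to at most 1. If $Q\in\mathcal M_R$, then (C1) and boundedness give $\|\Delta_e\|_{1/y_e}\lesssim\epsilon^{y_e}$, and (B.1) follows.

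If $F$ is a forest, interpolate between the $L^1\to L^\infty$ and $L^2\to L^2$ norms of $\Delta_e$. The Riesz–Thorin theorem gives $\|\Delta_e\varphi\|_{1/y}\lesssim\epsilon^y\|\varphi\|_{1/(1-y)}$ for $y\le\frac12$. Root each component of $F_0$, and define $m_u=w_u\prod_{c}\Delta_{uc}m_c$, where $c$ runs over the children of $u$. Let $y$ be the value on the edge from $u$ to its parent, with $y=0$ at a root. Hölder's inequality gives
$$\|m_u\|_{1/(1-y)}\lesssim\|w_u\|_{1/y_u}\prod_c\epsilon^{y_{uc}}\|m_c\|_{1/(1-y_{uc})}.$$
Induction towards the roots proves (B.1) in this case too.

By linear programming duality, the largest exponent in (B.1) equals the minimum over $\lambda\in[0,1]^{V(F_0)}$ of
$$\sum_u\lambda_u+\frac12\sum_{uw\in E(F_0)}(1-\lambda_u-\lambda_w)_++\sum_{u\in T}\Big\{\frac12+\frac12\Big(\frac12-\lambda_u\Big)_+\Big\}.$$
As in Lemma 2.3(i), there is a half-integral minimizer. A vertex of $T$ contributes $\frac34$ to the first and third sums when $\lambda_u=0$. Otherwise it contributes at least 1, and we reset its level to 1. Give level 1 to $S_0$ and level 0 to the leaves. These levels are feasible for $\beta^*(F)$, and their cost $c_F$ is at most $|S_0|$ plus the minimum above. This proves the first assertion.

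*The exponent $\beta$.* Let $A_0$ be the whole latent space, and put
$$A_{j+1}=\Big\{x\in A_j:\int_{A_j}|\Delta(x,y)|^2dy>C\epsilon\Big\}.$$
For large $C$, (C4) and Markov's inequality give $Q(A_{j+1})\le Q(A_j)/2$. So the depth $j(x)=\max\{j:x\in A_j\}$ is almost surely finite, and
$$\int_{j(y)\ge j(x)}|\Delta(x,y)|^2\,dy\le C\epsilon. \tag{B.2}$$
Cover the domain of $\mathcal J$ by the regions on which the depths are nondecreasing along some ordering of $V(F_0)$. On each region take absolute values and integrate the vertices from last to first, using (B.2) and Cauchy–Schwarz. A vertex with at least two earlier neighbors contributes $\lesssim\epsilon$. A vertex with $j\le1$ earlier neighbors contributes $\lesssim\epsilon^{j/2}$, with an extra factor $\epsilon^{3/4}$ if it lies in $T$.

Let $S$ consist of $S_0$ and the vertices of the first kind. Every edge of $F_0$ that avoids $S$ is counted at its later endpoint, and every pendant edge of $F$ that avoids $S$ is counted at its vertex in $T$. The total exponent is thus at least $c_F(1_S)\ge\beta(F)$. ∎

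### B.3. Coverage

Apply the algebraic identity (2.3) to $(\hat\pi,\hat f)$ with $d_{uw}=\Delta(x_u,x_w)$, and integrate:
$$\theta(Q)-\hat\theta=\sum_{F\ne\emptyset}\int\Big\langle\hat g_F(z(x)),\bigotimes_{uw\in E(F)}\Delta(x_u,x_w)\Big\rangle dx.$$
In each isolated coordinate, $\hat g_F$ has mean zero under $\hat\pi$. By (C2), integrating such a coordinate gives a factor $\lesssim\epsilon^{1/2}$. Expand the rest over blocks and coordinates. Under the hypotheses of Lemma B.1, Lemma B.2 bounds the term $F$ by $C\|\hat g_F\|_\infty\epsilon^{\beta^*(F)}$, or by $C\|\hat g_F\|_\infty\epsilon^{\beta(F)}$ when (T4) is included. For a forest kernel only forests occur, so the rank is not used.

Every exponent is at least $\frac12$. For large $n$, the extra factor $L$ in Step 4 therefore absorbs $C$.

Fix $\alpha>0$. Given $N_1$, either the checks hold with probability less than $\alpha$, or the interval in Step 4 contains $\theta(Q)$. By (A.1), the fallback interval misses $\theta(Q)$ with probability $O(L^{-2})$. The total non-coverage is at most $\alpha+o(1)$, uniformly in $Q$. Since $\alpha$ is arbitrary, (i) and (ii) follow.

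### B.4. Length

Let $P$ be a block model. For $i,j,l$ in blocks $a,b,c$, the sum in Step 1 equals $n\langle f_{a\cdot}-f_{b\cdot},f_{c\cdot}\rangle_\pi+O(\sqrt{nL})$, uniformly with probability $1-o(1)$. The values of the inner product at $c=a$ and $c=b$ differ by $\|f_{a\cdot}-f_{b\cdot}\|_\pi^2$, which is positive for $a\ne b$. So Step 1 recovers the blocks. After relabelling, $\hat\pi-\pi=O_P(n^{-1/2})$ and $\hat f-f=O_P(n^{-1})$. By Hoeffding's inequality, Step 2 labels every node correctly with probability $1-o(1)$.

The residuals then equal centered noise plus a blockwise constant of size $O_P(1/n)$. The statistics in (T1) are $O_P(\sqrt n)$ and $O_P(n)$. Those in (T2) are $O_P(\sqrt{nL})$ and $O_P(n^{3/2})$. Fact (N) gives (T3) and (T4). So all checks hold with probability $1-o(1)$.

Work on the event $|\hat f-f|\le\epsilon$, $|\hat\pi-\pi|\le\epsilon^{1/2}$. Replace $d_e$ by $d_e+(\hat f-f)_e$ in (2.3). This writes $\hat h_{E(F)}$ as a sum over graphs $F'$ with $E(F')\supseteq E(F)$. The term $F'$ is $g_{F'}$ contracted with $j=|E(F')\setminus E(F)|$ factors $\hat f-f$.

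Now apply the operators in (2.2) under $\hat\pi$. They annihilate the constant term $F'=\emptyset$. Suppose $F'\in\mathcal S(P)$ has $l$ isolated vertices outside $V(F)$. Each gives a factor $O(\epsilon^{1/2})$, because $g_{F'}$ is centered there under $\pi$. The term is therefore $O(\epsilon^{j+l/2})$.

The other isolated vertices of $F'$ are isolated in $F$. Lemma 2.3(iii) thus gives
$$\beta(P)\le\beta(F')\le\beta(F)+j+l/2,$$
and likewise for $\beta^*$. Substituting into Step 4 proves (iii). ∎

## Appendix C. Proof of Theorem 4.1

The *parity tensor* of order $j$ has entry $\prod_{a<b}D_{i_ai_b}$ at distinct indices $i_1,\dots,i_j$, and zero elsewhere. Its norm is the maximum of the associated multilinear form over unit vectors. Brubaker and Vempala (2009) proved that, for fixed $j$, this norm is $O(\sqrt n\,L^{(3j-1)/2})$ with probability $1-o(1)$ under $G(n,\frac12)$.

Put $\Lambda=L^{2\ell}$, and perform two checks:

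1. The parity tensors of orders $2,\dots,\ell$ have norm at most $\Lambda\sqrt n$.
2. The average of $D_{ij}D_{jk}D_{kl}D_{li}$ over distinct indices has modulus at most $L/n^2$.

If both hold, report $[0,L^{5\ell+1}n^{1-3\ell}]$. Otherwise report $[-1,1]$. Under $G(n,\frac12)$ the average in the second check is $O_P(n^{-2})$, so both checks hold with probability $1-o(1)$.

As in Section B.3, it suffices to show that $0\le\theta(Q)\lesssim L^{5\ell}n^{1-3\ell}$ whenever the checks hold with $Q$-probability at least $\alpha$. Write $\Delta=f_Q$, so that $|\Delta|\le1$. Let $\nu_a$ and $\varphi_a$ be its eigenvalues and orthonormal eigenfunctions. Powers of $\Delta$ below are operator powers.

*Four-cycles.* The average in the second check has mean $\gamma=\sum_a\nu_a^4$. Given one node, its kernel has conditional expectation $\Delta^4(x,x)=\|\Delta\,\Delta(x,\cdot)\|_2^2$. This lies in $[0,\gamma^{1/2}]$ and has mean $\gamma$, so its second moment is at most $\gamma^{3/2}$. Given two or three nodes, the conditional expectation is bounded by $|\Delta^2(x,y)|$ or $|\Delta^3(x,y)|$, so its second moment is at most $\gamma$. By (A.1) and (A.2),
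$$\gamma\lesssim Ln^{-2}+\gamma^{3/4}n^{-1/2}+\gamma^{1/2}n^{-1}.$$
Hence $\gamma\lesssim L/n^2$.

*Cliques.* Let $\tau_j$ be the supremum of $|K_j(\psi_1,\dots,\psi_j)|$ over unit functions in $L^2$, where
$$K_j(\psi_1,\dots,\psi_j)=\int\prod_{a<b\le j}\Delta(x_a,x_b)\prod_{a\le j}\psi_a(x_a)\,dx.$$
Thus $\tau_0=\tau_1=1$. We show by induction that $\tau_j\lesssim\Lambda n^{(1-j)/2}$ for $1\le j\le\ell$.

Let $T$ be the average of $\prod_{a<b}D_{i_ai_b}\prod_a\psi_a(X_{i_a})$, so that $\mathbb ET=K_j(\psi_1,\dots,\psi_j)$. The first check and Markov's inequality for the sums $\sum_i\psi_a(X_i)^2$ give $|T|\lesssim\Lambda n^{(1-j)/2}$ with probability at least $\alpha/2$.

Conditioning on a set $V$ of nodes multiplies each remaining $\psi_a$ by a function bounded by 1. The conditional expectation of the kernel is therefore at most $\tau_{j-|V|}\prod_{a\in V}|\psi_a(X_a)|$ in modulus. By (A.1) and the induction hypothesis,
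$$\mathrm{Var}(T)\lesssim\sum_{s=1}^jn^{-s}\tau_{j-s}^2\lesssim\Lambda^2n^{1-j}.$$
Now (A.2) completes the induction.

*Conclusion.* Each path of $H_\ell$ integrates to $\Delta^4$. Expanding in eigenfunctions,
$$0\le\theta(Q)=\sum_{a_1,\dots,a_\ell}\nu_{a_1}^4\cdots\nu_{a_\ell}^4\,K_\ell(\varphi_{a_1},\dots,\varphi_{a_\ell})^2\le\gamma^\ell\tau_\ell^2\lesssim L^{5\ell}n^{1-3\ell}.$$

For the last assertion, give level 1 to both ends of $\ell-2$ of the paths and level 0 to all other vertices. Exactly $2+8+2(\ell-2)$ edges are left uncovered, each of weight $\frac12$. The cost is $2(\ell-2)+\ell+3=3\ell-1$. ∎

## Appendix D. Proofs of Theorems 5.1 and 5.2

### D.1. The alternatives

Fix $F\in\mathcal S(P)$. Let $V_+$ be its set of non-isolated vertices and $V_0$ its set of isolated ones. Since $g_F\ne0$, there are unit vectors $B_e\in\mathbb R^m$ and functions $|\psi_u|\le1$ with
$$\gamma:=\mathbb E_P\Big[\Big\langle g_F(X),\bigotimes_eB_e\Big\rangle\prod_{u\in V(F)}\psi_u(X_u)\Big]\ne0.$$
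We may take $\psi_u$ centered for $u\in V_0$, since $g_F$ is centered in those coordinates.

Consider levels $\lambda\in\{0,\frac12,1\}^{V_+}$. A *satellite* is a level-0 vertex with a neighbor at level $\frac12$. Call $\lambda$ *admissible* if every satellite has exactly one neighbor at level $\frac12$, at least one at level 1, and none at level 0.

Fix an admissible $\lambda$, a small $c>0$, a number $p\le n^{-1/2}$, and $t\in[0,1]^{V(F)\cup E(F)}$. Let $p_u=1$, $p$ or $1/n$ according as $\lambda_u=0$, $\frac12$ or 1. In the model $Q_t$, each node has a variable $X$ and a *role* in $V_+\cup\{0\}$. Relative to the latent law of $P$, their joint density is
$$c\,t_up_u\ \text{ for role }u\in V_+,\qquad1-c\sum_{u\in V_+}t_up_u+\frac c{\sqrt n}\sum_{u\in V_0}t_u\psi_u(x)\ \text{ for role }0.$$
A node with role $u\in V_+$ also carries factors $(\zeta_e)_{e\ni u}$, independent of $X$:

- If $\lambda_u>0$, every $\zeta_e$ equals 1.
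- If $u$ is a level-0 leaf, $\zeta_e$ equals $n^{-1/2}$ or 1 according as its neighbor has level 0 or 1.
- If $u$ is a satellite, draw $W\sim N(0,1)$. On the edge to level $\frac12$, put $\zeta_e=2\Phi(\tau_eW)-1$, where $\tau_e\in[0,1]$ is a parameter. Put $\zeta_e=\mathrm{sign}(W)$ on one other edge, and $\zeta_e=1$ on the rest.
- For any other level-0 vertex, draw signs $(s_e)_{e\ni u}$ uniformly subject to $\prod_es_e=1$. Put $\zeta_e=s_en^{-1/4}$ or $s_e$ according as the other end of $e$ has level 0 or 1.

If nodes $i,j$ have roles $u<w$ with $e=uw\in E(F)$, set
$$\Delta_{ij}=c\,t_e\,\zeta_{e,i}\,\zeta_{e,j}\,\psi_u(X_i)\psi_w(X_j)\,B_e,\qquad\Delta_{ji}=J\Delta_{ij}.$$
For all other pairs set $\Delta_{ij}=0$. The dyad $(i,j)$ is drawn with density
$$1+\big\langle\Sigma(X_i,X_j)^{-1}\Delta_{ij},\ D_{ij}-f(X_i,X_j)\big\rangle \tag{D.1}$$
relative to $P_{X_i,X_j}$. By Assumption 1, this is a probability density for small $c$. It shifts the mean of $D_{ij}$ by exactly $\Delta_{ij}$. Each coordinate of the shift has rank at most $r^2$, so $Q_t\in\mathcal Q(P)$.

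**Lemma D.1.** The difference $\theta(Q_t)-\theta(P)$ is a polynomial in $t$ of degree at most $r^2$. The coefficient of the product of all the variables is
$$\frac{r!}{(r-v(F))!}\ \gamma\,c^{\,v(F)+|E(F)|}\,n^{-i(F)/2}\prod_{u\in V_+}\Big(p_u\,\mathbb E\prod_{e\ni u}\zeta_e\Big). \tag{D.2}$$

*Proof.* By (2.3), the difference is the sum over $F'\neq\emptyset$ of $\mathbb E_{Q_t}\langle g_{F'},\bigotimes_e\Delta_e\rangle$. Each edge of $F'$ contributes one factor $t_e$. Each non-isolated vertex must have a role $u\in V_+$, and it contributes $t_u$.

An isolated vertex is integrated against the marginal density $1+cn^{-1/2}\sum_{u\in V_0}t_u\psi_u$. The constant term integrates to zero, so this vertex contributes one factor $t_u$ with $u\in V_0$.

The product of all the variables thus arises exactly when these choices define an isomorphism from $F'$ to $F$. There is one such choice for each injection $V(F)\to[r]$. By the symmetry of $h$, they contribute equally. ∎

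Let $Q_t^\circ$ be obtained from $Q_t$ by setting $t_u=0$ at isolated and level-1 vertices, and $t_e=0$ on edges between two level-0 vertices.

**Lemma D.2.** The laws of the $n$-node network under $Q_t$ and $Q_t^\circ$ are within $Cc$ in total variation, where $C$ depends only on $r,m,\kappa$.

*Proof.* Removing the level-1 roles changes the latent law of one node by at most $rc/n$ in total variation. Removing the terms with $u\in V_0$ changes it by $O(c^2/n)$ in $\chi^2$ divergence. Over $n$ nodes, both steps cost $O(c)$. The roles are now independent of the $X_i$.

Condition on all $X_i$, on which nodes have a level-$\frac12$ or satellite role, and on the roles and factors of those nodes. By admissibility, the dyads touching those nodes have the same law in both models and are independent of the other dyads. Among the remaining nodes, the roles and factors are i.i.d. Let $\Delta'$ be built from an independent copy of them. By (D.1), the conditional $\chi^2$ divergence satisfies
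$$1+\chi^2=\mathbb E\prod_{i<j}\big(1+\langle\Delta_{ij},\Sigma_{ij}^{-1}\Delta'_{ij}\rangle\big)\le\mathbb E\exp\sum_{i<j}\langle\Delta_{ij},\Sigma_{ij}^{-1}\Delta'_{ij}\rangle.$$

For an edge $e\ni u$ between level-0 vertices, consider $1\{i\text{ has role }u\}\,\zeta_{e,i}$. It is bounded by $n^{-1/4}$. Its mean is zero unless $u$ is a leaf, in which case the mean is at most $n^{-1/2}$. The exponent is therefore a sum of at most $r^4$ forms
$$\frac{c^2}{\kappa}\sum_{i\ne j}M_{ij}Y_iZ_j.$$
Here the $|M_{ij}|\le1$ are fixed and the pairs $(Y_i,Z_i)$ are independent, with $|Y_i|,|Z_i|\le n^{-1/2}$ and $|\mathbb EY_i|,|\mathbb EZ_i|\le1/n$. By Hölder's inequality, it suffices to show that $\mathbb E\exp(s\sum_{i\ne j}M_{ij}Y_iZ_j)\le e^{Cs}$ for small $s>0$.

Center $Y_i$ and $Z_i$. The constant term is at most 1. The two linear terms are sub-Gaussian with bounded variance proxy. The quadratic term is four times the average, over a uniform subset $A$ of the nodes, of its part with $i\in A$ and $j\notin A$. Jensen's inequality and two applications of Hoeffding's lemma bound its moment generating function by the largest value of $\mathbb E\exp(Cs\,g^\top M_{A\times A^c}\,g'/n)$, where $g,g'$ are independent standard Gaussian vectors. This is at most $e^{C's^2}$, because $\|M/n\|_{\rm HS}\le1$ (Vershynin, 2018, Lemma 6.2.2).

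Another application of Hölder's inequality combines the terms. Hence $\chi^2=O(c^2)$. ∎

### D.2. Proof of Theorem 5.1

Choose $F\in\mathcal S(P)$ and $\lambda\in\{0,1\}^{V_+}$ with $c_F(\lambda)=\beta(P)$. There are no level-$\frac12$ vertices, so $\lambda$ is admissible and $Q_t^\circ$ generates the same network law as $P$. Take $c$ so small that $Cc\le\alpha$ in Lemma D.2.

In (D.2), a level-1 vertex contributes $n^{-1}$, and an edge between level-0 vertices contributes $n^{-\omega_e}$. So (D.2) is a nonzero constant times $n^{-\beta(P)}$. All norms on polynomials of bounded degree are equivalent. Hence $|\theta(Q_t)-\theta(P)|\ge c_0n^{-\beta(P)}$ for some $t$ in the cube. ∎

### D.3. Proof of Theorem 5.2

*Choice of levels for (i).* Take $F\in\mathcal S(P)$ with $\beta^*(F)=\beta^*(P)$. Among its half-integral minimizers, choose one that maximizes the sum of the levels of the non-leaves. We check that it is admissible.

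Let $w$ be a satellite. Its edge to level $\frac12$ is not pendant, so $w$ has degree at least two. If $w$ had a leaf neighbor, we could give $w$ level 1 and that leaf level 0. The cost would change by at most $1-\frac14-\frac34=0$, contradicting our choice. So $w$ lies on no pendant edge. If $w$ had a second neighbor below level 1, raising $w$ to $\frac12$ would change the cost by at most $\frac12-\frac14-\frac14=0$. This is again a contradiction.

*Choice of levels for (ii).* Take $F\in\mathcal S(P)$ with $k$ vertices, and put $\lambda\equiv\frac12$. This is admissible, and $c_F(\lambda)=k/2$. We check that every $Q_t$ lies in $\mathcal V_n$.

Put $d_{uw}=D_{uw}-f(X_u,X_w)$ in (2.3), and take the conditional expectation under $Q_t$ given $\mathcal F_V$. A support graph has at least $k-|V|$ vertices outside $V$, and each contributes a factor $O(n^{-1/2})$. For an isolated vertex, this is the size of the perturbation of the law of $X$. For a non-isolated vertex, it bounds the probability of a nonzero role. Hence
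$$|\mathbb E_{Q_t}(h\mid\mathcal F_V)-\theta(P)|\le Cn^{-(k-|V|)_+/2},$$
and (A.1) gives $\mathrm{Var}_{Q_t}(U_n)\le C_0n^{-k}$.

*The reduction.* The input is a graph on $N=r^2n$ vertices with edges coded by signs. Under the planted law, each vertex belongs to the clique $K$ with probability $p=N^{-1/2-\delta'}$, where $\delta'=\min(\delta,1)/(4r)$. Put $c=\mu=1/\log n$, and draw $t$ uniformly from the cube. The first $n$ vertices become the nodes of the network.

For each edge $e$ of $F$ joining a satellite to level $\frac12$, reserve a separate set $C_e$ of $n$ further vertices. Process the $n\times n$ sign matrix between the nodes and $C_e$ as follows.

1. Replace each $+1$ by a draw from $N(\mu,1)$. Replace each $-1$ by a draw from the density proportional to $(2\varphi_0-\varphi_\mu)_+$, where $\varphi_\mu$ is the $N(\mu,1)$ density.
2. Multiply on the right by a Haar-distributed orthogonal matrix, obtaining $G$.
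3. Draw $\varrho^2\sim\chi^2_n$ and put $b=\min\{1,\varrho/(2\sqrt n)\}$. Set $G^e=bG+\sqrt{1-b^2}\,Z'$, where $Z'$ is a fresh standard Gaussian matrix.

Step 1 turns a uniform sign into $N(0,1)$, up to total variation $\int(\varphi_\mu-2\varphi_0)_+=n^{-\omega(1)}$. In Step 2, the indicator vector of $K\cap C_e$ becomes $|K\cap C_e|^{1/2}$ times a uniform unit vector. The product of that unit vector and $\varrho$ is standard Gaussian. Also, $b<1$ except with exponentially small probability. So, given $K$ and up to total variation $o(1)$,
$$G^e_{ij}=\tau_e\,1\{i\in K\}\,W_{e,j}+Z^e_{ij},\qquad\tau_e=\mu\,\{|K\cap C_e|/(4n)\}^{1/2},$$
where all $W_{e,j}$ and $Z^e_{ij}$ are independent standard normal variables.

Next draw $X_1,\dots,X_n$ from $P$. Independently give each node the provisional role $u$ with probability $ct_u$, for each satellite or level-$\frac12$ vertex $u$, and role 0 otherwise. Suppose $i,j$ have provisional roles $u<w$ forming an edge $e$. Define a sign $\sigma_{ij}$:

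- If both roles have level $\frac12$, take the sign of the input edge $ij$.
- Otherwise take the sign of the entry of $G^e$ whose row is the level-$\frac12$ node and whose column is the satellite node.

Draw the dyad from (D.1) with $\Delta_{ij}$ replaced by $\sigma_{ij}\,c\,t_e\psi_u(X_i)\psi_w(X_j)B_e$. Draw all other dyads from $P_{X_i,X_j}$.

*Law of the output.* The density (D.1) is affine in $\sigma_{ij}$, so independent signs can be replaced by their means. If the input is $G(N,\frac12)$, these means are zero, and the output is within $o(1)$ of $P$.

Suppose instead that a clique is planted. Given $K$ and the $W_{e,j}$, the signs are independent. Their means are $1\{i,j\in K\}$ in the first case. In the second case, with $j$ the satellite node, they are $1\{i\in K\}\{2\Phi(\tau_eW_{e,j})-1\}$. Change to 0 the role of every provisional level-$\frac12$ node outside $K$. The resulting roles are i.i.d., and a level-$\frac12$ role $u$ has probability $ct_up$.

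Thus, given $t$ and the $\tau_e$, the output is within $o(1)$ of $Q_t^\circ$. By Lemma D.2, it is within $o(1)$ of $Q_t$.

*Separation.* With probability $1-o(1)$, every $\tau_e$ is at least $\mu\sqrt p/4$. A satellite contributes $\mathbb E|2\Phi(\tau_eW)-1|\asymp\tau_e$ to (D.2). This matches the cost $\frac14$ of its edge to level $\frac12$, up to logarithms and a factor $n^{-\delta'/2}$. So for large $n$, the modulus of (D.2) is at least $n^{-c_F(\lambda)-2r\delta'}$.

Consider polynomials $\Pi$ on the cube with degree at most $r^2$ and largest coefficient of modulus 1. The measure of $\{|\Pi|\le\eta\}$ tends to zero as $\eta\to0$, uniformly in $\Pi$. This follows from compactness, since a nonzero polynomial vanishes on a null set. As $t$ is uniform and independent of the $\tau_e$, with probability $1-o(1)$ we have
$$|\theta(Q_t)-\theta(P)|\ge n^{-c_F(\lambda)-\delta}=\delta_n.$$
So $Q_t$ belongs to the alternative in (2.1) with probability $1-o(1)$.

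Composing a polynomial-time test of (2.1) with the reduction gives a polynomial-time test for planted clique. Its total error exceeds the type-I plus worst-case type-II error of the original test by at most $o(1)$. Assumption 2 completes the proof. ∎
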